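# Islands Around Islands and Nearly Algebraic Escape for Area-Preserving Quadratic Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study escape from the area-preserving quadratic maps $T_a(x,y)=(1-ax^2-y,\,x)$. Let $p_n$ be the area of the set of points which stay in a fixed box for $n$ steps and later go to infinity. It has been conjectured since the 1980s that the hierarchy of elliptic islands makes $p_n$ decay like a power of $n$. We prove that for every $\varepsilon>0$ there is a set of parameters of positive Lebesgue measure on which $p_n\ge\exp(-(\log n)^{1+\varepsilon})$ for all large $n$. On a set of parameters of Hausdorff dimension one we obtain a power law lower bound. The same results hold for the standard map with an arbitrarily small hole. The proof constructs an infinite sequence of islands around islands, each of them connected to the hole.

## 1. Introduction

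Picture a conservative system in which stable islands lie in a chaotic sea, and open a hole in the sea. Points inside the islands never find the hole. How long do the others take? If $p_n$ is the measure of the points which escape, but only after time $n$, how slowly does $p_n$ decay? Is slow decay an accident of special parameters, or is it seen with positive probability when the parameter is chosen at random?

The decay rate of $p_n$ is the first of the questions on open systems raised by Pianigiani and Yorke [PY]. Demers [D] took these questions beyond uniform hyperbolicity by proving exponential escape for certain logistic maps $1-ax^2$. Exponential escape is now known, under conditions on the hole, for Collet–Eckmann maps [BDM] and for dispersing billiards [DWY]. Polynomial escape has been proved when a neutral orbit is built into the system, as in [DF].

Smooth area-preserving maps with islands are expected to behave differently. Experiments on the quadratic map and its relatives [CL, K, CS] show a power law, a phenomenon known as stickiness. Meiss and Ott [MO] explained it by a Markov model on a tree of islands around islands, and later work predicts a universal exponent [CK, AFM]. See [Me] for a survey. These conclusions rest on numerics and on models.

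The rigorous literature concerns the existence of islands. Duarte [Du] and Gorodetski [Go] found infinitely many for residual sets of parameters of the standard map. De Simoi [DS] showed that almost every large parameter has only finitely many of the simplest kind. Simó and Treschev [ST] found islands near the separatrices of nearly integrable maps. We know of no earlier quantitative lower bound for the stickiness of the island hierarchy that holds on a set of parameters of positive measure.

In this paper we prove such a bound for the area-preserving version of the logistic family. It falls short of the conjecture in two respects. On sets of positive measure we obtain $\exp(-(\log n)^{1+\varepsilon})$, whereas a power law is $\exp(-\alpha\log n)$. We also prove no upper bound, and so say nothing about the universal exponent.

Several of our tools are classical. The approximation of a separatrix layer by standard maps is due to Chirikov [C]; see also [PT]. Hénon maps appear as rescaled returns of the standard map in [Du]. The matching method for exponentially small splitting is Lazutkin's, completed by Gelfreich [Ge]. Moutsinas [Mou] obtained the splitting at the $1{:}3$ resonance under the assumption that a Stokes constant is nonzero. We prove the version we need, including the nonvanishing of this constant for the Hénon map. Positivity in the Borel plane was used for the corresponding saddle-center problem by Gelfreich and Sauzin [GS].

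The paper is organized as follows. Section 2 states the results. Section 3 contains three facts about the Hénon and standard maps. In Section 4 we construct the renormalization, and in Section 5 we select parameters and prove the theorems.

### 1.1 The Survival Probability

Let $F$ preserve area and let $\mathcal H$ be an open set, the hole. We put
$$p_n=\operatorname{area}\{w:\ F^iw\notin\mathcal H\text{ for }0\le i\le n,\ \ F^iw\in\mathcal H\text{ for some }i>n\}.$$
Points which never escape are not counted. The presence of islands therefore gives no lower bound by itself.

## 2. Setting and Statement of Results

### 2.1 A Class of Area-Preserving Maps

The substitution $u=\frac12-ax$, $v=\frac12-ay$ conjugates $T_a$ to the Hénon map
$$H_b(u,v)=(u^2-u-v+b,\;u),\qquad b=\tfrac54-a .$$
The origin is a fixed point of $H_0$ with multipliers $e^{\pm2\pi i/3}$.

Fix a large $R_0$ and a small $\varepsilon_0$, to be specified in Section 4. Let $\mathbb D\subset\mathbb C^2$ be the bidisc of radius $2R_0$ and let $\mathbb S=[-R_0,R_0]^2$.

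**Definition 2.1.** The class $\mathcal M$ consists of the holomorphic maps $F:\mathbb D\to\mathbb C^2$ with $\det DF=1$ and $\sup|F-H_0|<\varepsilon_0$. We call $F$ *real* if it sends real points to real points.

Each $F\in\mathcal M$ has a fixed point $O(F)$ near the origin. We measure its distance from resonance by
$$s(F)=3\bigl(1+\operatorname{tr}DF(O(F))\bigr).$$
Thus $s(H_b)=2b+O(b^2)$.

### 2.2 The Hole

For real $F\in\mathcal M$, the hole is the complement of $[-\frac72,\frac72]^2$. For $H_b$ with $b$ small, every orbit which leaves this square tends to infinity. We also use the *exit region*
$$\mathcal X=\{(u,v)\in\mathbb R^2:\ u\ge4,\ u\ge|v|\}.$$

### 2.3 Statement of Results

**Theorem 2.2.** *Let $(F_b)$ be a holomorphic family in $\mathcal M$, defined near $b=0$ and real for real $b$. Suppose that $s(F_0)=0$ and $\frac{d}{db}s(F_b)>0$ at $b=0$.*

*(a) For every $\varepsilon>0$, the set of $b>0$ such that*
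$$p_n\ge\exp\bigl(-(\log n)^{1+\varepsilon}\bigr)\quad\text{for all large }n$$
*has Lebesgue density one at $0$ from the right.*

*(b) The set of $b$ such that $p_n\ge n^{-\alpha}$, for some $\alpha$ and all large $n$, has Hausdorff dimension one.*

*In particular, both conclusions hold for $T_a$ as $a\uparrow\frac54$.*

The next theorem allows small holes. We write the standard map as
$$S_K(x,y)=(2x+K\cos2\pi x-y,\;x).$$

**Theorem 2.3.** *Let $\mathcal H\subset\mathbb R^2/\mathbb Z^2$ be a nonempty open set whose closure avoids $(0,\frac13)$, $(\frac13,0)$ and $(\frac13,\frac13)$. Then for every large integer $m$ and every $\varepsilon>0$, the bound in (a) holds for $S_K$ on a set of $K\in[2m,2m+1]$ of positive measure. The bound in (b) holds on a subset of Hausdorff dimension one.*

### 2.4 Renormalization

Let $F,F'\in\mathcal M$ be real. We call $F'$ a *renormalization* of $F$ if there are $n\ge2$ and a real injective holomorphic map $\mathsf C:\mathbb D\to\mathbb D$, with constant Jacobian, such that

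- $F^i\mathsf C(\mathbb D)$ lies in the unit bidisc for $0\le i\le n$;
- $F^n\circ\mathsf C=\mathsf C\circ F'$ on $(F')^{-1}\mathbb D$.

An *exit arc* for $F$ is a path in $\mathbb S$ with one end in $\mathcal X$, whose other end has its whole forward orbit in $[-1,1]^2$.

The proof has three steps.

1. When $s=s(F)>0$ is small, the separatrices of a saddle of period three bound a small triangle around $O(F)$. The chaotic layer along this triangle contains a ladder of standard maps, whose values of $\log K$ are spaced about $s$ apart. Some of them contain renormalizations of $F$.
2. An exit arc for such a renormalization produces an exit arc for $F$, at a cost in area which depends only on $s$.
3. We select parameters for which this can be repeated forever, with $s$ decreasing very slowly.

Step 3 is possible because a ladder offers about $1/s$ renormalizations and $\int_0 ds/s$ diverges. This is the reason for working at the $1{:}3$ resonance.

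## 3. Two Model Maps

### 3.1 Escape from the Resonant Point

We consider curves satisfying
$$\Gamma(t+1)=H_0^3\Gamma(t),\qquad \Gamma(t)=\bigl(ct^{-2}+O(t^{-3}),\ -t^{-1}+O(t^{-2})\bigr)\quad(t\to-\infty)\tag{1}$$
for some constant $c$. Write $\Gamma(t)=(U_0(t),U_2(t-1))$ and $H_0\Gamma(t)=(U_1(t),U_0(t))$. Then
$$\begin{aligned}U_2(t-1)+U_0(t)+U_1(t)&=U_0(t)^2,\\ U_0(t)+U_1(t)+U_2(t)&=U_1(t)^2,\\ U_1(t)+U_2(t)+U_0(t+1)&=U_2(t)^2,\end{aligned}\tag{2}$$
and $(U_0,U_1,U_2)=(0,1,-1)/t+O(t^{-2})$.

**Lemma 3.1.** *If $\Gamma:\mathbb R\to\mathbb R^2$ is continuous and satisfies (1), then $\Gamma(t_*)$ lies in the interior of $\mathcal X$ for some $t_*$.*

*Proof.* Put $A=U_0$, $B=-U_1$, $C=U_2$ and $g=B^2-A$. Subscripts $\pm$ denote values at $t\pm1$. By (2),
$$C=B+g,\qquad A_+=C^2-g=A+g(2B+g),$$
$$B_+=C+A_+(1-A_+),\qquad g_+=g+B_+^2-C^2 .$$
Summing the increments of $A$ from $-\infty$ gives $c=1-c$. Hence $A,B,g>0$ and $A<1$ for $t\ll0$.

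If $A,B,g>0$ and $A_+\le1$, then $A_+\ge A+g^2$, $B_+>B$ and $g_+\ge g$. So there is a first $t_1$ with $A(t_1)=1$, and $A,B,g>0$ for all $t\le t_1$.

At time $t_1-1$ we have $B=\sqrt{1+g}-g$ and $1-A=g(2B+g)$. Since $C_-^2=A+g_->A$, we also have $B>\sqrt A+A(1-A)$. Squaring gives
$$g>g(2B+g)\bigl[2A^{3/2}+A^2(1-A)\bigr].$$
The bracket is increasing on $[0,1]$. If $g\le0.32$, then $2B+g>1.97$ and $A=B^2-g>0.367$, so the bracket exceeds $0.52$. This contradicts the inequality, so $g>0.32$.

At time $t_1$, the value of $g$ is unchanged, $B=\sqrt{1+g}>1.148$ and $C>1.468$. Therefore
$$A_+-1=g(2B+g)>0.83,\qquad A_+/C=B+g(1-1/C)>1.24 ,$$
and $B_+=C-A_+(A_+-1)<0$.

It follows that $B(t_2)=0$ for some $t_2\in(t_1,t_1+1)$. At $t_2$ we have $A>0$ and $A(A-1)=C_->\sqrt A$, so $A>1.7$. The point $\Gamma(t_2+1)=(A^2+A,-A)$ is interior to $\mathcal X$. $\Box$

### 3.2 Splitting at the Resonance

The next lemma will show that the Stokes constant of $H_0$ is not zero.

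**Lemma 3.2.** *Let $\Gamma^u$ and $\Gamma^s$ be holomorphic near $\{\operatorname{Re}t\le0,\ |t|\ge R\}$ and $\{\operatorname{Re}t\ge0,\ |t|\ge R\}$ respectively, and $O(1/|t|)$ there. Suppose that $\Gamma^u$ satisfies (1). Then $\Gamma^u-\Gamma^s$ is not $O(|t|^{-2}e^{-2\pi|t|})$ on the imaginary axis.*

*Proof.* Suppose that it is. The $U_k$ are polynomials in the components of $\Gamma^u$. Apply Cauchy's formula to them on the left domain, and to the same polynomials in $\Gamma^s$ on the right domain. Adding the two gives
$$U_k(t)=\int\frac{d\nu_k(r)}{t-r},\qquad\int e^{2\pi|r|}\,d|\nu_k|<\infty,$$
where $\nu_k$ is carried by the circle $|r|=R$ and the imaginary axis. So $U_k$ has an asymptotic series $\sum a_nt^{-n-1}$ as $t\to-\infty$. Its Borel transform
$$\hat U_k(p)=\sum a_n\frac{(-i)^{n+1}p^n}{n!}=-i\int e^{-ipr}\,d\nu_k(r)$$
is bounded on $|p|<2\pi$. This transform turns products into convolutions on $[0,p]$, and translation of $t$ by $r$ into multiplication by $e^{ipr}$.

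We first normalize the series. From (2),
$$U_0(t+1)-U_0(t)=U_2^2-U_1^2,\qquad U_1(t+1)-U_1(t)=U_0(t+1)^2-U_2^2 .$$
Suppose two formal solutions with our leading terms first differ in $(U_0,U_1)$ by $(a,a')t^{-n}$. These identities give $-na=2a$, and then $-na'=-2a'$. So a formal solution is determined by the coefficient of $t^{-2}$ in $U_1$, and all formal solutions are translates of one another.

The reversed triple $\bigl(U_0(-t),U_2(-t-1),U_1(-t-1)\bigr)$ is also a formal solution. Hence exactly one translate is fixed by reversal, and by uniqueness it has real coefficients. We pass to this translate, whose transforms are still bounded.

For real $p$ we may now write $\hat U_0=-Y$ with $Y$ real, $\hat U_1=-i\zeta$ with $\zeta(0)=1$, and $\hat U_2=ie^{ip}\bar\zeta$. The first two equations of (2) become
$$2\operatorname{Im}\zeta=Y+Y*Y,\qquad \zeta*\zeta=Y+e^{ip/2}M,\qquad M:=2\operatorname{Im}(e^{ip/2}\bar\zeta).\tag{3}$$
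For $0<p<2\pi$, let $\mathcal C_p$ be the convex cone $\{0<\arg<p/2\}$. We claim that $\zeta(p)\in\mathcal C_p$.

Expanding (3) at $0$ gives $\operatorname{Im}\zeta'(0)=\frac14$, so the claim holds for small $p$. Suppose it holds on $(0,p)$. Arguments add under multiplication, so $(\zeta*\zeta)(r)\in\mathcal C_r$ for $0<r\le p$. By (3), $Y$ and $M$ are positive on $(0,p]$, and then so is $\operatorname{Im}\zeta$. Positivity of $\operatorname{Im}\zeta(p)$ and $M(p)$ means exactly that $\zeta(p)\in\mathcal C_p$. The claim follows by continuity.

Finally, $\operatorname{Im}(\zeta*\zeta)(p)=M(p)\sin(p/2)$. Let $p\to2\pi$. Since $\zeta$ is bounded, the right side tends to $0$, while the left side tends to
$$\int_0^{2\pi}\operatorname{Im}\bigl(\zeta(r)\zeta(2\pi-r)\bigr)\,dr .$$
The integrand is positive by the claim, which is a contradiction. $\Box$

### 3.3 A Window in the Standard Family

We let $S_K$ act on $\mathbb C^2$ and write its orbits as $(x_n,x_{n-1})$. Put $\bar m=m+\frac13$. For $K=2\bar m$, the sequence $\bar x_n$ with $\bar x_{3k}=0$ and $\bar x_{3k\pm1}=\bar m$ is an orbit.

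**Lemma 3.3.** *For each large integer $m$ there are a real invertible affine map $L$ and a nonconstant real affine function $K(b)=2\bar m+o(1)$ with the following properties.*

*(a) As $m\to\infty$, $L^{-1}S_{K(b)}^3L\to H_b$ locally uniformly in $(u,v,b)\in\mathbb C^3$. The corresponding orbits satisfy $x_n-\bar x_n\to0$ for $-1\le n\le3$.*

*(b) For real $|b|\le1$, every orbit starting in $L(\mathcal X\cap\mathbb S)$ has $|x_n-\bar x_n|>\frac1{50}$ for some $n\ge0$.*

*Proof.* Let $\psi(x)=2x+K\cos2\pi x$, with $|K-2\bar m|\le1$. For $|a|,|a'|\le1$ consider the equations
$$\psi(x_1)=a+x_2,\qquad\psi(x_2)=x_1+a' .$$
By contraction they have a unique solution with $|x_i-\bar m|\le\frac1{50}$. It has the form $x_1=Y(a,a')$, $x_2=Y(a',a)$, with $Y=\bar m+O(1/m)$. Writing $D=2\sqrt3\,\pi m$, we have
$$\partial_{a'}Y=\frac1{\psi'(x_1)\psi'(x_2)-1}=D^{-2}(1+O(1/m)).$$
Along an orbit which stays within $\frac1{50}$ of $\bar x_n$, the points $a_k=x_{3k}$ satisfy $Y(a_k,a_{k+1})+Y(a_k,a_{k-1})=\psi(a_k)$. With $g(a)=\psi(a)-2Y(a,a)$, this reads
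$$(1+o(1))(a_{k+1}-a_k)-(1+o(1))(a_k-a_{k-1})=D^2g(a_k).\tag{4}$$
Here $g''=-8\pi^2m(\cos2\pi a+O(1/m))$ and $\partial_Kg=\cos2\pi a+O(1/m)$. Hence there are real $a_c=O(1/m)$ and $K_c=2\bar m+O(1/m)$ at which $g=g'=0$. Put
$$\ell=\frac1{4\pi^2mD^2},\qquad a(u)=a_c-\ell\bigl(u-\tfrac32\bigr),\qquad K(b)=K_c+\ell D^{-2}\bigl(\tfrac94-b\bigr).$$
On bounded sets, (4) converges to $u_{k+1}-2u_k+u_{k-1}=(u_k-\frac32)^2-\frac94+b$, which is the recurrence of $H_b$.

Let $L$ be the affine part at the origin, for $K=K_c$, of the chart $(u,v)\mapsto\bigl(a(u),Y(a(u),a(v))\bigr)$. The chart differs from $L$ by $o(\ell D^{-2})$, and only in the second component. This proves (a).

For real $|a_k|\le\frac1{50}$, $u_k\ge4$ and $|b|\le1$, equation (4) gives
$$(1+o(1))(u_{k+1}-u_k)\ge(1+o(1))(u_k-u_{k-1})+0.99\bigl(u_k-\tfrac32\bigr)^2-3.3 .$$
If $u_0\ge4$ and $u_{-1}\le u_0+o(1)$, then $u_k$ increases by at least $2$ at each step. This proves (b). $\Box$

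## 4. Construction of the Renormalization

The constants are chosen in the following order.

- $R_0\ge10$ is fixed in Section 4.2 and depends only on $H_0$.
- $\varepsilon_0$ is fixed in Lemma 4.3.
- $m$ is so large that the maps of Lemma 3.3 are within $\varepsilon_0/4$ of $H_b$ on $\mathbb D$ for $|b|\le1$, and that the estimates of Section 4.5 hold.
- The *scale* $Z$ is a power of two, large in terms of all of these.

We use the parameter $\kappa=\log K$ and write $F^*_\kappa=L^{-1}S_K^3L$. For large $m$, the function $s(F^*_\kappa)$ has a simple real zero $\kappa_0$ close to $b=0$. Let $\mathcal W$ be a complex disc about $\kappa_0$ on which $|b|<\varepsilon_0/4$. Put
$$\Sigma_Z=\{z:\ Z/2<|z|<4Z,\ |\arg z|<1/10\}.$$
Constants $c,C>0$ are independent of $F$ and $Z$. Limits as $Z\to\infty$ are uniform in $F$.

**Proposition 4.1.** *Let $Z$ be large. To each $F\in\mathcal M$ with $z=1/s(F)\in\Sigma_Z$ one can assign numbers $\lambda,\Psi$ and a holomorphic family $(F^\kappa)_{\kappa\in\mathcal W}$ in $\mathcal M$. They depend continuously on $F$, holomorphically along holomorphic families, and are real for real $F$ and $\kappa$. Moreover:*

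*(a) $\lambda=z^{-1}+O(Z^{-2})$ and $\Psi=2\pi^2z+O(\log Z)$.*

*(b) $F^\kappa\to F^*_\kappa$ uniformly on $\mathbb D\times\mathcal W$ as $Z\to\infty$.*

*For an integer $j$ with $j\lambda-\Psi\in\mathcal W$, put $\mathcal R_jF=F^{j\lambda-\Psi}$. If $F$ is real, then:*

*(c) $\mathcal R_jF$ is a renormalization of $F$, with $|\det D\mathsf C|\ge e^{-CZ}$.*

*(d) Every exit arc for $\mathcal R_jF$ has a subpath $\gamma$ such that $F^T\mathsf C(\gamma)$ is an exit arc for $F$ for some $T\le CZ^3$, and $F^i\mathsf C(\gamma)\subset\mathbb S$ for $0\le i\le T$.*

The proof occupies the rest of this section. Throughout, $G=F^3$.

### 4.1 Normal Forms

We use two classical theorems.

*Birkhoff's resonant normal form* [AKN]. Near $O(F)$ there is an area-preserving chart in which $F$ is, up to terms of degree six, a linear map $\Lambda$ of order three composed with the time-$\frac13$ map of a $\Lambda$-invariant polynomial Hamiltonian $h$. The chart has uniform size, depends holomorphically on $F$, and is real for real $F$.

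*Moser's normal form* [Mos, SM]. Near a fixed point with multipliers off the unit circle, a holomorphic area-preserving map has an area-preserving chart in which it takes the form
$$(\xi,\eta)\mapsto(\xi e^{\mu(I)},\ \eta e^{-\mu(I)}),\qquad I=\xi\eta.\tag{5}$$
The chart is constructed by a recursion and bounded by majorants. Over a compact family of maps it therefore has uniform size and bounds, and it depends holomorphically on parameters.

Orbits of $H_0$ satisfy $u_{n+3}-u_n=u_{n+2}^2-u_{n+1}^2$. So in the coordinates $(x,y)=-(v,u)$, the cubic part of $h$ is $-xy(x+y)$. For $F\in\mathcal M$ we restore this form by a linear change commuting with $\Lambda$. Then
$$h=-\tfrac{\delta_0}3(x^2+xy+y^2)-xy(x+y)+\dots,\qquad\delta_0=s+O(s^2).$$
Up to a translation and a constant, the displayed terms equal $xy(\delta_0-x-y)$. Hence $h$ has three saddles, permuted by $\Lambda$. They have the same critical value and the same exponents $\pm\delta$, where $\delta=s+O(s^2)$.

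Treat $\delta$ and the higher coefficients of $h$ as independent parameters. Let $O_1$ denote a holomorphic function of $(x,y,\delta)$ vanishing at the origin, and put $q=x(\delta-x)$. An area-preserving affine change close to the identity puts two of the saddles at $(0,0)$ and $(\delta,0)$. After subtracting the critical value,
$$h=q^2k(x)+yq(1+O_1)+y^2O_1 .$$
By the implicit function theorem, $h=0$ has a holomorphic branch $y=q\,w(x)$. A shear moves it to $y=0$, and the vector field on this line is $v=q(1+O_1)$.

Since $v'(0)=\delta$ and $v'(\delta)=-\delta$, the function $1/v-1/q$ is holomorphic. Replace $x$ by its image under the flow of $q\partial_x$ for time $\int_0^x(1/v-1/q)$. This turns $v$ into $q$. Rescaling $y$ to preserve area, we reach coordinates in which
$$h=yq(x)+y^2O_1,\qquad G=(\text{time-one map of }h)+O\bigl((|x|+|y|+|\delta|)^6\bigr).\tag{6}$$

In the rescaled coordinates $(x,y)/\delta$, any $O(Z)$ iterates of $G$ in a bounded region are within $O(\delta^4)$ of the flow of $h$. That flow is in turn close to the flow of $xy(1-x-y)$ over a bounded time. In particular, $G$ has saddles $Q_0$ and $Q_1$ near $(0,0)$ and $(\delta,0)$, and $F^\iota Q_1=Q_0$ for a fixed $\iota\in\{1,2\}$.

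Apply Moser's theorem at $Q_0$ to the rescaled map $G^Z$, whose hyperbolicity is uniform. We obtain a chart $P(\xi,\eta)$ on a fixed bidisc. We normalize it to have Jacobian $\delta^2$ and $\partial_\xi x=\delta$ at the origin.

Since $G$ commutes with the normal form of $G^Z$, it commutes with its linear part. Being area-preserving, $G$ is then also of the form (5). Its exponent satisfies
$$\mu(I)=\lambda(1+O(I)),\qquad\lambda=\delta+O(\delta^5).$$
This defines $\lambda$. (Uniform charts of this kind go back to Fontich and Simó [FS].)

Put $E=\delta^2\int_0^I\mu$ and define
$$\Phi^u(t,E)=P\bigl(e^{\mu t},Ie^{-\mu t}\bigr),\qquad\Phi^s(t,E)=F^{-\iota}P\bigl(Ie^{\mu(t+t_1)},e^{-\mu(t+t_1)}\bigr).$$
We extend both by the rule $G\Phi(t,E)=\Phi(t+1,E)$. Both preserve area. Let $\Gamma^{u}(t)=\Phi^{u}(t,0)$ and $\Gamma^{s}(t)=\Phi^{s}(t,0)$. The constant $t_1=O(Z)$ is chosen so that $x(\Gamma^s(t))-x(Q_1)\sim-\delta e^{-\lambda t}$ as $t\to+\infty$. The passage near the saddle is given exactly by
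$$F^\iota\Phi^s(t,E)=\Phi^u\bigl(t+t_1+\mu^{-1}\log I,\ E\bigr).\tag{7}$$

### 4.2 The Separatrices in Complex Time

The separatrix of $h$ on $y=0$ is $x=\chi(t)=\delta/(1+e^{-\delta t})$. Its poles nearest to $0$ are $t_\pm=\pm i\pi/\delta$. Let $d(t)$ be the distance from $t$ to the set of poles.

Introduce area-preserving coordinates $(\tau,\mathcal E)$ by $x=\chi(\tau)$ and $\mathcal E=yq(x)$. For bounded $\delta\tau$ and large $d=d(\tau)$, we have $|x|+|\delta|\asymp d^{-1}$ and $|q|\asymp d^{-2}$. By (6), on $|\mathcal E|\le d^{-5}$ the map $G$ has the form
$$\tau'=\tau+1+O(d^{-4}+|\mathcal E|d^3),\qquad\mathcal E'=\mathcal E+O(d^{-8}).\tag{8}$$
For $\mathcal E=O(d^{-7})$, Cauchy's estimates give
$$DG=\begin{pmatrix}1+O(d^{-5})&O(d^3)\\O(d^{-9})&1+O(d^{-3})\end{pmatrix}.\tag{9}$$

**Lemma 4.2.** *There is $R$ such that, for $|\delta t|\le10$, $d(t)\ge R$ and $\operatorname{Re}(\delta t)\le|\delta|d(t)/2$, the point $\Gamma^u(t)$ has coordinates*
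$$\tau=t+O(d^{-3}),\qquad\mathcal E=O(d^{-7}).\tag{10}$$
*The same holds for $\Gamma^s(t)$ when $\operatorname{Re}(\delta t)\ge-|\delta|d(t)/2$.*

*Proof.* For bounded $\delta t$ with $\operatorname{Re}(\delta t)\le-1$, this is the $O(\delta^4)$ comparison in rescaled coordinates, since the parametrized unstable manifold depends holomorphically on the map.

In the stated region we have $d(t-r)\ge(d(t)+r)/8$ for $r\ge0$. Start from a point $t-n$ covered by the first case, and apply (8) inductively at $t-n,\dots,t-1$. The increments of $\mathcal E$ sum to $O(d^{-7})$, and then the increments of $\tau-t$ sum to $O(d^{-3})$. For $\Gamma^s$ use $G^{-1}$. $\Box$

Now let $F\to H_0$ and $Z\to\infty$. Then $\chi(t_\pm+t)\to1/t$. By Montel's theorem, $\Gamma^u(t_\pm+t)$ has limits $\Gamma^u_0(t)$ on $\{\operatorname{Re}t\le|t|/3,\ |t|>R\}$. Each limit satisfies $\Gamma_0^u(t+1)=H_0^3\Gamma_0^u(t)$, and also (10) with $\chi=1/\tau$ and $d=|t|$.

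The limit is unique. Given two limits, let $M$ be the supremum of $|t|^3|\Delta\tau|+|t|^7|\Delta\mathcal E|$ over real $t\le-R'$. Summing (9) from $-\infty$ gives first $\Delta\mathcal E=O(M|t|^{-9})$ and then $\Delta\tau=O(M|t|^{-5})$. So $M=0$ for large $R'$.

It follows that the convergence holds without passing to subsequences, and that $\Gamma_0^u$ is real. The same argument defines $\Gamma_0^s$ on the opposite sector.

In the coordinates $(u,v)$, the curve $\Gamma_0^u$ satisfies (1), so Lemma 3.1 applies to it. We fix $R_0$ so that $H_0^i\Gamma_0^u(t)$ lies in $[-R_0+1,R_0-1]^2$ for $t\le t_*$ and $0\le i\le2$.

### 4.3 Estimating the Splitting

In rescaled variables, $\Phi^u$ and $\Phi^s$ are charts of uniform size around the midpoint of the separatrix. So the transition map
$$(\Phi^s)^{-1}\Phi^u(t,E)=\bigl(t+\alpha(t,E),\ E+V(t,E)\bigr)$$
is defined for $|t|\le cZ$ and $|E|\le cZ^{-3}$. The functions $\alpha$ and $V$ are $O(Z)$ and have period one in $t$. Their nonconstant Fourier modes therefore sum to $O(e^{-cZ})$ when $\operatorname{Im}t$ is bounded. Write $V(t)=V(t,0)$.

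**Lemma 4.3.** *If $\varepsilon_0$ is small and $Z$ is large, then for bounded $\operatorname{Im}t$,*
$$V(t)=A\bigl(\cos2\pi(t-t_0)+O(e^{-cZ})\bigr),\qquad\log A=-2\pi^2/\delta+O(1).$$
*Here $t_0$ is bounded. The quantities $t_0$ and $\log A$ depend holomorphically on $F$ and are real for real $F$.*

*Proof. Step 1: the mean.* Let $\omega=u\,dv$ and write $F^*\omega-\omega=d\sigma$. Then $G^*\omega-\omega=d\sigma_3$, where $\sigma_3=\sigma+\sigma\circ F+\sigma\circ F^2$ has the same value at $Q_0$ and $Q_1$. Integrating along either separatrix gives
$$\int_{\Gamma[t,t+1]}\omega=\sigma_3(\Gamma(t))-\sigma_3(Q_0).$$
Consider the loop formed by $\Gamma^u[0,1]$, $\Gamma^s[0,1]$, a path joining their initial points, and the $G$-image of that path. The integral of $\omega$ around it vanishes. In the chart $\Phi^s$ this says
$$\int_0^1V(t)\bigl(1+\partial_t\alpha(t,0)\bigr)\,dt=0.\tag{11}$$

*Step 2: a nearly periodic function.* Write $\Gamma^s$ as a graph $\mathcal E=e^s(\tau)$. Let $D(t)$ be the value of $\mathcal E-e^s(\tau)$ at $\Gamma^u(t)$. It is defined near the segment $[t_-,t_+]$, away from its ends. The graph is invariant, so (9) gives
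$$D(t+1)=e^{\beta(t)}D(t),\qquad\beta\text{ holomorphic},\quad\beta=O(d^{-3}).$$

We remove $\beta$ by a standard device. Let $\ell$ be a segment or half-line which is close to vertical. For $t$ between $\ell$ and $\ell+1$, put
$$\nu(t)=\frac1{2i}\int_\ell\beta(r)\cot\pi(r-t)\,dr .$$
With the right orientation of $\ell$, the analytic continuation of $\nu$ satisfies $\nu(t+1)-\nu(t)=\beta(t)$. Near $\ell$ and away from its ends, $|\nu|\le C(\sup|\beta|+\int_\ell|\beta|)$. On a half-line along which $\beta$ decays integrably, $\nu$ has a limit at infinity.

Let $\ell$ be the part of $[t_-,t_+]$ on which $d\ge R$. Then $\Pi=De^{-\nu}$ is periodic and $\nu=O(R^{-2})$.

*Step 3: the Stokes constant.* Define $D_0$ in the same way from $\Gamma_0^u$ and $\Gamma_0^s$. Step 2 on a half-line shows that $D_0e^{-\nu}$ is periodic, and it tends to $0$ at $i\infty$. Hence $D_0(t)e^{-2\pi it}$ has a limit $\theta$ as $\operatorname{Im}t\to+\infty$. The relation $D_0(t+1)=(1+O(|t|^{-3}))D_0(t)$ makes this convergence uniform in the sector $|\operatorname{Re}t|\le|t|/4$.

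Suppose $\theta=0$. Then $D_0=O(e^{-4\pi\operatorname{Im}t})$. Define $\varrho(t)\to0$ by requiring $\Gamma_0^s(t+\varrho(t))$ and $\Gamma_0^u(t)$ to have the same coordinate $\tau$. By (9),
$$\varrho(t+1)-\varrho(t)=O(|t|^3|D_0|).$$
Apply the device of Step 2 to this difference multiplied by $e^{-2\pi it}$. It shows that $\varrho$ is a periodic function plus $O(e^{-2\pi\operatorname{Im}t})$. Since $\varrho\to0$, we get $\varrho=O(e^{-2\pi\operatorname{Im}t})$.

As $(\Gamma_0^s)'=O(|t|^{-2})$, it follows that $\Gamma_0^u-\Gamma_0^s=O(|t|^{-2}e^{-2\pi|t|})$ on the upper imaginary axis. By reality the same holds on the lower one. This contradicts Lemma 3.2, so $\theta\ne0$.

*Step 4: matching.* Write $\approx$ when a ratio can be made as close to $1$ as we wish by taking first $R$ large, and then $\varepsilon_0$ and $1/Z$ small.

Compute the Fourier coefficients $\Pi_k$ on horizontal segments at distance about $2R$ from the poles, using $t_-$ for $k>0$ and $t_+$ for $k<0$. On these segments $D(t)\approx D_0(t-t_\mp)$. We obtain
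$$\Pi_1\approx\theta e^{-2\pi^2/\delta},\qquad\Pi_{-1}\approx\bar\theta e^{-2\pi^2/\delta},\qquad|\Pi_k|\le\bigl|Ce^{-2\pi^2/\delta}\bigr|^{|k|}\quad(k\ne0).$$

The $E$-component of $(\Phi^s)^{-1}$ and the function $\mathcal E-e^s(\tau)$ both vanish on $\Gamma^s$. Both coordinate systems preserve area, and $d\tau/dt=1+o(1)$ along $\Gamma^s$. So their transverse derivatives agree up to a factor $1+o(1)$. By (10) we conclude that $V\approx D\approx\Pi$ for $|\operatorname{Im}t|\le cZ$.

Now (11) forces $\Pi_0=O(|e^{-2\pi^2/\delta}|)$. Computing the coefficients of $V$ on the lines $\operatorname{Im}t=\mp cZ$ gives
$$V_{\pm1}\approx\Pi_{\pm1},\qquad|V_k|\le C|V_1|e^{-cZ(|k|-1)}\quad(k\neq0).$$
A second use of (11) gives $V_0=O(e^{-cZ}|V_1|)$.

Fix $R$ and $\varepsilon_0$ so that $V_1e^{2\pi^2/\delta}$ and $V_{-1}e^{2\pi^2/\delta}$ lie within $|\theta|/2$ of $\theta$ and $\bar\theta$ respectively. They then have bounded holomorphic logarithms, and we define $A$ and $t_0$ by $V_{\pm1}=\frac12Ae^{\mp2\pi it_0}$. $\Box$

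### 4.4 The Return Map

The transition map preserves area, so $\partial_EV(t,0)=O(e^{-cZ})$ for bounded $\operatorname{Im}t$. Let $\alpha_0$ be the mean of $\alpha(\cdot,0)$. Take $|E|\le CZ|A|$, and compose the transition map with (7) and with $G^j$. In the chart $\Phi^u$, the map $F^{3j+\iota}$ becomes
$$\begin{aligned}E'&=E+A\bigl(\cos2\pi(t-t_0)+O(e^{-cZ})\bigr),\\ t'&=t+j-\frac\Psi\lambda+\frac1\lambda\log\frac{\lambda E'}A+O(e^{-cZ}),\end{aligned}\tag{12}$$
where
$$\Psi=-\lambda(\alpha_0+t_1)-\log\frac A{\delta^2\lambda^2}.$$
We use the second line of (12) only when $\operatorname{Re}(E'/A)\ge\frac1{10}$. Part (a) of Proposition 4.1 follows from Lemma 4.3.

The composition (12) is an area-preserving map for any complex $j$. Given $\kappa\in\mathcal W$, put $j=(\kappa+\Psi)/\lambda$ and $K=e^\kappa$. From now on $(x,y)$ denotes the affine coordinates given by
$$x=t-t_0,\qquad\frac EA=\frac{1+\lambda p}{\lambda K},\qquad y=x-p.\tag{13}$$
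On bounded sets, (12) reads
$$p'=p+K\cos2\pi x+o(1),\qquad x'=x+\lambda^{-1}\log(1+\lambda p')+o(1).$$
Call this map $S$. It converges to $S_K$ locally uniformly on $\mathbb C^2$. We define $F^\kappa=L^{-1}S^3L$, and (b) follows.

If $j$ is an integer, then $S$ represents $F^{3j+\iota}$. The orbits involved stay within $O(1/Z)$ of $O(F)$. We take for $\mathsf C$ the composition of $L$, the affine change (13) and $\Phi^u$. Its Jacobian is a constant comparable to $|A|$. This proves (c).

### 4.5 Transporting Exit Arcs

Let $F$ be real, so that $A,\lambda>0$. We prove (d) in three stages, passing to subpaths as needed.

*Leaving the island.* Map the exit arc by $L$ and iterate it under $S$. For large $m$ and $Z$, one end satisfies $|x_n-\bar x_n|<\frac1{200}$ forever. By Lemma 3.3(b) and compactness, the other end has $|x_n-\bar x_n|>\frac1{60}$ after a bounded number of steps.

Stop at the first time that $x$ oscillates by $\frac1{100}$ along the path, and cut the path so that the oscillation is exactly $\frac1{100}$. Then $y$ oscillates by at most $\frac1{50}$. Since $K$ is large, after one more iterate $x$ oscillates by more than $1$. We cut again, so that the range of $x$ has length $1$ and $p$ oscillates by at most $2$. All this happens in a compact set independent of $Z$.

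Call a path a *sweep at height $r$* if the range of $x$ has length $1$ and $|E/A-r|\le\frac1{20}$ along it. By (13), we have produced a sweep with $\lambda r=K^{-1}+o(1)\le\frac1{40}$.

*Crossing the layer.* Take a sweep with $\frac14\le r\le\frac1{40\lambda}$. By (12), $E'/A$ takes every value within $0.9$ of $r$. Put $r'=\max(r-\frac12,\frac14)$, and choose a subpath on which the range of $E'/A$ is $[r'-\frac1{20},r'+\frac1{20}]$.

On this subpath the logarithmic term in (12) oscillates by at least $1/(10\lambda r')\ge4$. So its image contains a sweep at height $r'$. We choose the integer $j=O(Z^2)$ afresh so that $t'$ is bounded on that sweep.

After $O(Z)$ such steps the height is $\frac14$. The transition map then gives a path in the chart $\Phi^s$ on which $t$ is bounded and $E$ runs from $0$ to $-A/2$ within $[-A/2,0]$.

*Following the outer separatrix.* The negative $\xi$-axis of the chart $P$ is the curve $\Gamma^u(i\pi/\lambda+t)$, $t\in\mathbb R$. Since $i\pi/\lambda-t_+\to0$, this curve is uniformly close to $\Gamma_0^u(t)$ for $t\le t_*$, after decreasing $\varepsilon_0$ if necessary. In particular it ends in the interior of $\mathcal X$, with a uniform margin.

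Choose an integer $k=O(Z)$ such that $\xi_*=-e^{\lambda(t_*-k)}$ lies well inside the domain of $P$. Apply $F^\iota G^{Z^3}$ to our path. As long as the orbit remains in the chart $P$, the image has coordinates
$$\xi=Ie^{\mu(t+t_1+Z^3)},\qquad|\eta|\le e^{-cZ^2}.$$
This expression for $\xi$ vanishes at the first end of the path and is less than $\xi_*$ at the second. Cut the path at the first point where it equals $\xi_*$. The remaining points do stay in the chart.

A further $k$ iterates of $G$ magnify errors by at most $e^{CZ}$. They carry the path close to $\{\Gamma^u(i\pi/\lambda+t):t\le t_*\}$, with its last point in $\mathcal X$. Its first point lies on the stable manifold of $Q_0$ and stays near $O(F)$ forever.

We have obtained an exit arc for $F$ in $O(Z^3)$ iterates, all of them in $\mathbb S$. This completes the proof of Proposition 4.1. $\Box$

## 5. Lower Bounds for the Survival Probability

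### 5.1 The Amount that Escapes Late

**Lemma 5.1.** *Let $F_0,\dots,F_k\in\mathcal M$ be real, with $F_{i+1}=\mathcal R_{j_i}F_i$ at scale $Z_i$. Then for $F_0$,*
$$p_n\ge\exp\Bigl(-C\sum_{i<k}Z_i^3\Bigr)\qquad\text{for }n\le2^k.$$

*Proof.* The segment from $O(F_k)$ to $(5,0)$ is an exit arc for $F_k$. Apply Proposition 4.1(d) $k$ times. We obtain points $w_k,\dots,w_0\in\mathbb S$ with
$$w_i=F_i^{T_i}\mathsf C_i(w_{i+1}),\qquad T_i\le CZ_i^3,\qquad w_0\in\mathcal X,$$
and all intermediate iterates lie in $\mathbb S$.

By Cauchy's estimates, the maps $F_i$ and $\mathsf C_i$ are uniformly Lipschitz near $\mathbb S$. So a disc $B$ about $w_k$ of radius $\exp(-C\sum Z_i^3)$ follows this chain to within $\frac1{10}$. Hence every point of $B'=\mathsf C_0\cdots\mathsf C_{k-1}(B)$ enters the hole under $F_0$.

By the definition of a renormalization, every point of $B'$ first spends at least $2^k$ iterates in $[-1,1]^2$. The area of $B'$ is bounded below by Proposition 4.1(c). $\Box$

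### 5.2 Parameter Windows

A *$Z$-family* is a holomorphic family $(F_z)_{z\in\Sigma_Z}$ in $\mathcal M$, real for real $z$, with $s(F_z)=1/z$. All estimates below are uniform over $Z$-families.

We record the resonances that can be reached from $F^*_\kappa$ in at most one further renormalization. A *mark* is a real $\kappa_i\in\mathcal W$ together with an operator $\mathcal G_i$, which is either the identity or some $\mathcal R_j$ at a fixed scale. We require that $\mathcal G_i$ be defined near $F^*_{\kappa_i}$, and that $\kappa\mapsto s(\mathcal G_iF^*_\kappa)$ have a simple zero at $\kappa_i$. We denote the derivative at this zero by $1/w_i$. The point $\kappa_0$, with the identity, is a mark.

Fix a mark and a $Z$-family with $Z$ large. By Proposition 4.1(b), the function $\kappa\mapsto s(\mathcal G_iF_z^\kappa)$ has a simple zero $\kappa_i(z)=\kappa_i+o(1)$, holomorphic in $z$. Define the *phase*
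$$\varphi_i(z)=\frac{\Psi+\kappa_i(z)}{\lambda}.$$
On $\Sigma_Z$ we have
$$\varphi_i=(2\pi^2+o(1))z^2,\qquad\varphi_i-\varphi_{i'}=(\kappa_i-\kappa_{i'}+o(1))z.\tag{14}$$
By Cauchy's estimates these relations may be differentiated near $[Z,2Z]$.

Since $j\lambda-\Psi=\kappa_i(z)+\lambda(j-\varphi_i(z))$, whenever $j-\varphi_i(z)$ is bounded we have
$$\frac1{z'}:=s(\mathcal G_i\mathcal R_jF_z)=(1+o(1))\,\frac{j-\varphi_i(z)}{w_iz}.\tag{15}$$
For a fixed $\rho\in2^{\mathbb Z}$, define the *window*
$$W_{i,\rho}=\Bigl\{z\in[Z,2Z]:\ \frac{w_iz}{j-\varphi_i(z)}\in[1.2\rho Z,\ 1.8\rho Z]\text{ for some }j\in\mathbb Z\Bigr\}.$$
Membership means that $\varphi_i(z)$ lies, modulo $1$, in an interval of length at least $|w_i|/(4\rho)$. This interval depends only on $z/Z$. We fix $k_0\ge1$ with $2^{-k_0}\le|w_0|/4$, so that
$$W_{0,\,2^{-k_0}}=[Z,2Z].\tag{16}$$

**Lemma 5.2.** *Let $z_1\in W_{i,\rho}$, with associated integer $j$, and let $Z$ be large. Then $z\mapsto z'$ has a univalent inverse branch*
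$$f:\Sigma_{\rho Z}\to\{|z-z_1|\le C/Z\},\qquad|f'|\asymp Z^{-2},$$
*and the maps $\mathcal G_i\mathcal R_jF_{f(z')}$ form a $\rho Z$-family. The set $f([\rho Z,2\rho Z])$ contains every real $z$ within $2Z^{-5/4}$ of $z_1$. The constants may depend on $i$ and $\rho$.*

*Proof.* Regard $Z/z'$ as a function of $Z(z-z_1)$. By (14) and (15), on any fixed disc it is within $o(1)$ of an affine function of slope $-4\pi^2/w_i$. The value of that affine function at $0$ lies in $[\frac1{1.8\rho},\frac1{1.2\rho}]$. All the assertions follow by inverting it. $\Box$

By (16) we can always renormalize, at the price of dividing the scale by a constant. The next two lemmas show that the scale can usually be increased instead.

**Lemma 5.3.** *There are marks with distinct $\kappa_i$ and $\sum|w_i|=\infty$.*

*Proof.* For every large $Z$, the family $F^*_\kappa$, parametrized by $z=1/s$, is a $Z$-family, with $dz/d\kappa=-(1+o(1))z^2/w_0$. By (14), its phase $\varphi_0$ takes an integer value $j$ at more than $Z^2$ points of $[Z,2Z)$.

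By (15), $s(\mathcal R_jF^*_\kappa)$ vanishes at each such point, with $\kappa$-derivative $(4\pi^2+o(1))z^2/w_0^2$. So each of these points is a mark with $|w_i|\ge cZ^{-2}$. Every dyadic scale contributes at least $c$ to the sum. $\Box$

**Lemma 5.4.** *For each $\varepsilon_1>0$ there is a finite set of marks with the following property. Let $Z$ be large, let $\rho\in\{1,2,4\}$, and let $J\subset[Z,2Z]$ be an interval of length at least $\sqrt Z$. Then the windows $W_{i,\rho}$ cover all but a proportion $\varepsilon_1$ of $J$.*

*Proof.* Put $l_i=\min(|w_i|/20,1)$, and choose finitely many marks with $\sum l_i>2/\varepsilon_1$. We may assume $|J|\le2\sqrt Z$, so that $z/Z$ varies by $o(1)$ on $J$. Then $W_{i,\rho}$ contains the set $J_i$ of $z\in J$ for which $\varphi_i(z)$ lies in a fixed arc of length $l_i$ in $\mathbb R/\mathbb Z$.

Let $i\ne i'$, and let $\varphi=a\varphi_i+a'\varphi_{i'}$ with integers $(a,a')\neq(0,0)$. By (14) there are two cases.

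- If $a+a'\ne0$, then $|\varphi'|\ge cZ$ and $|\varphi''|\le C$.
- If $a+a'=0$, then $|\varphi'|\ge c$ and $|\varphi''|\le C/Z$.

In both cases, integration by parts gives $\int_Je^{2\pi i\varphi}=O(1)=o(|J|)$. So $(\varphi_i,\varphi_{i'})$ becomes equidistributed on the two-torus.

The sets $J_i$ therefore have relative measures $l_i+o(1)$, and they are pairwise independent up to $o(1)$. By Chebyshev's inequality, the uncovered proportion is at most $1/\sum l_i+o(1)$. $\Box$

### 5.3 Proof of Theorem 2.2

For every large $Z$, the given family, parametrized by $z=1/s$, is a $Z$-family.

**Part (a).** Fix $0<\gamma<\min(1,\varepsilon/3)$ and put $B=2^{2/\gamma}$. Let $\varepsilon_1$ be small, to be chosen below, and take the marks of Lemma 5.4. Let $h_*$ be so large that the estimates of Section 5.2 hold for these marks and for $\kappa_0$ at all scales $Z\ge2^{h_*}$. Choose an integer $c_0>h_*$ and define a slowly rising ceiling
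$$c_k=c_0+\lfloor\gamma\log_2(k+1)\rfloor .$$

A *piece* of generation $k$ consists of a $Z$-family, with $Z=2^{h_k}$ and $h_k\le c_k$, and an interval $J\subset[Z,2Z]$ of length at least $\sqrt Z$. We start with the given family, $h_0=c_0$ and $J=[Z,2Z]$. A piece with $h_k<h_*$ is discarded.

For any other piece, put $\rho=2^{\min(2,\,c_{k+1}-h_k)}$. Divide $J$ into intervals of length between $Z^{-5/4}$ and $2Z^{-5/4}$, and treat each of them as follows.

*Case 1.* The interval meets some $W_{i,\rho}$. We apply Lemma 5.2 with that window.

*Case 2.* It meets none of them. We apply Lemma 5.2 with the window (16).

In either case the image interval has length at least $cZ^{3/4}$. So we obtain a piece of generation $k+1$.

Give the initial interval normalized Lebesgue measure. The map from a piece back to the initial parameter is a composition of inverse branches, and so it is univalent on $\Sigma_Z$. By Koebe's theorem, its distortion on $[Z,2Z]$ is bounded by an absolute constant $C_1$. The conditional probability of Case 2 is therefore at most $C_1\varepsilon_1$.

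Let $Y_k=c_k-h_k$. In Case 1 we have $Y_{k+1}\le\max(Y_k-1,0)$, and in Case 2 we have $Y_{k+1}\le Y_k+k_0+1$. Let $M_k$ be the integral of $B^{Y_k}$ over the pieces of generation $k$. Then $M_0=1$ and
$$M_{k+1}\le1+\bigl(B^{-1}+C_1\varepsilon_1B^{k_0+1}\bigr)M_k .$$
Choose $\varepsilon_1$ so that the factor in parentheses is at most $\frac12$. Then $M_k\le2$ for all $k$. By Markov's inequality, the total discarded measure is at most
$$\sum_k2B^{h_*-c_k}\le2B^{h_*-c_0+1}\sum_k(k+1)^{-2}.$$
This tends to $0$ as $c_0\to\infty$.

A parameter which is never discarded has an infinite sequence of renormalizations. The operators $\mathcal G_i$ use only finitely many scales, so the first $k$ renormalizations have scales at most $Ck^\gamma$. Lemma 5.1 with $k=\lceil\log_2n\rceil$ gives
$$p_n\ge\exp\bigl(-C(\log n)^{1+3\gamma}\bigr).$$
Such parameters fill a proportion $1-o(1)$ of $[2^{c_0},2^{c_0+1}]$ as $c_0\to\infty$. This proves (a).

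**Part (b).** Fix a large $Z$, and use only the mark $\kappa_0$, with $\rho=1$. By (14), Lemma 5.2 supplies at least $cZ^2$ inverse branches from $[Z,2Z]$ into itself. After keeping a fixed fraction of them, we may assume that their images are separated by at least $1/Z$. Their derivatives are comparable to $Z^{-2}$, and each carries a new $Z$-family.

Repeating this construction produces a Cantor set. By the mass distribution principle, its Hausdorff dimension is at least
$$\frac{\log(cZ^2)}{\log(CZ^2)} .$$
Each of its parameters has infinitely many renormalizations, all at scale $Z$. Lemma 5.1 gives $p_n\ge n^{-CZ^3}$ for $n\ge2$. Letting $Z\to\infty$ proves (b). $\Box$

### 5.4 Proof of Theorem 2.3

For every large $m$, the maps $L^{-1}S_K^3L$ of Lemma 3.3 form a family as in Theorem 2.2, after a small translation of $b$. The set $L([-1,1]^2)$ and its next two images project to small neighborhoods of the three excluded points. So they miss $\mathcal H$.

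Let $I_1\times I_2$ be a closed square in $\mathcal H$. Apply the first stage of Section 4.5 with $S=S_K$. In a bounded number of steps it turns any exit arc into a path on which the range of $x$ has length $1$ and $y$ oscillates by at most $\frac1{50}$.

Choose a subpath on which $x$ runs, modulo $1$, across an interval of fixed length inside $I_2$. For large $K$, the coordinate $x$ oscillates by more than $1$ on the next iterate, while $y\in I_2$. That iterate therefore meets $I_1\times I_2$.

Thus the chain in the proof of Lemma 5.1 can be continued into $\mathcal H$ in boundedly many steps, and the lemma holds for $S_K$ with this hole. The parameters selected in Section 5.3 give both conclusions. $\Box$
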